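# Spaces of knots detect exotic smooth structures, but only on closed nonorientable 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space of unparametrized, unoriented smooth knots in a Cappell–Shaneson fake $\mathbb{RP}^4$ is not homotopy equivalent to the corresponding space for $\mathbb{RP}^4$, although the two manifolds are homeomorphic. For every connected manifold other than a closed nonorientable 4-manifold, the whole homotopy type of the space of knots or links is a homeomorphism invariant. We also compare smooth and locally flat arcs in 4-manifolds in all degrees.

## 1. Introduction

For a smooth manifold $M$, let
$$\mathrm{Kn}(M)=\mathrm{Emb}^s(S^1,M)/\mathrm{Diff}(S^1)$$
be the space of smooth submanifolds diffeomorphic to a circle. Viro [V] asked whether the algebraic topology of spaces of knots in a 4-manifold is sensitive to the smooth structure. He considered closed simply connected manifolds. Arone and Szymik [AS] posed the question for arbitrary manifolds. The best previous results known to me all assert insensitivity:

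* The $(2n-7)$-type of $\mathrm{Emb}^s(S^1,M^n)$ is a homeomorphism invariant [AS]. For $n=4$ this covers $\pi_0$ and $\pi_1$.
* For compact *simply connected* 4-manifolds, the homotopy types of spaces of knots and links are homeomorphism invariants (Knudsen–Kupers [KnK]).
* The Dax invariant, which governs $\pi_1$ of the space of arcs in a 4-manifold, is topological. Smooth and locally flat arc spaces have the same $\pi_1$ (Lin–Xie–Zhang [LXZ], Cha [C]; see also [CK]).

A homeomorphism between smooth 4-manifolds has a Casson–Sullivan class $\mathrm{cs}\in H^3(M;\mathbb Z/2)$, recalled in §2.

**Theorem A.** *Let $Q$ be a smooth manifold homeomorphic to $\mathbb{RP}^4$. Then $\mathrm{Kn}(Q)\simeq \mathrm{Kn}(\mathbb{RP}^4)$ if and only if $\mathrm{cs}=0$. If $\mathrm{cs}\ne0$, the mod 2 cohomology rings of these spaces are not isomorphic as algebras over the Steenrod algebra.*

The Cappell–Shaneson manifolds [CS] are homeomorphic to $\mathbb{RP}^4$ [HKT] but not smoothly $s$-cobordant to it. They have $\mathrm{cs}\neq0$, since otherwise smoothing theory would give a diffeomorphism $Q\times\mathbb R\cong\mathbb{RP}^4\times\mathbb R$, and hence an $s$-cobordism. So spaces of knots do detect exotic smooth structures.

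**Theorem B.** *Let $M,M'$ be homeomorphic connected smooth $n$-manifolds without boundary, $n\geq4$, not necessarily compact. If $M$ is a closed nonorientable 4-manifold, assume $w_1\smile\mathrm{cs}=0$. Then for every closed 1-manifold $L$ there is a $\mathrm{Diff}(L)$-equivariant equivalence*
$$\mathrm{Emb}^s(L,M)\simeq\mathrm{Emb}^s(L,M').$$
*In particular $\mathrm{Kn}(M)\simeq\mathrm{Kn}(M')$.*

Since $\mathrm{cs}$ is additive, a connected topological manifold has at most two homotopy types of knot spaces. Theorem A shows that this bound is attained.

Let $K=\mathrm{Emb}^s_\partial(I,D^4)$ be the space of long knots. A superscript $t$ denotes locally flat embeddings.

**Theorem C.** *For a smooth 4-manifold $W$ with boundary, every homotopy fibre of $\mathrm{Emb}^s_\partial(I,W)\to\mathrm{Emb}^t_\partial(I,W)$ is equivalent to $K$. If $W$ is contractible, so is $\mathrm{Emb}^t_\partial(I,W)$.*

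As $K$ is simply connected, this contains the comparison of fundamental groups mentioned above.

The proof of Theorem A uses reversal of knots in an essential way. It distinguishes $\mathrm{Emb}^s(S^1,Q)$ from $\mathrm{Emb}^s(S^1,\mathbb{RP}^4)$ as $O(2)$-spaces. I do not know whether they differ once the action is forgotten.

**Outline.** Knot spaces see the smooth structure only through a choice of a short arc in each tangent direction, which we call a spray. Arcs across a contractible manifold bounded by the Poincaré sphere show that changing the smooth structure changes the spray only near one point (§4). For a fake $\mathbb{RP}^4$, the change at that point is measured by an integer not divisible by 4 (§§5, 6.4). This obstructs the existence of a family of smooth knots resembling the family of projective lines (§6).

## 2. Conventions and quoted results

Embedding spaces are the simplicial sets of smooth, respectively locally flat, families. The subscript $\partial$ means neat arcs that agree near their ends with a fixed smooth neat arc. Fibres, limits, spaces of sections and group actions are homotopy-theoretic, and $/\!/$ is the homotopy quotient. Equivariant equivalences are Borel equivalences. Recall that $\mathrm{Kn}(M)\simeq \mathrm{Emb}^s(S^1,M)/\!/O(2)$. Cohomology has $\mathbb Z/2$ coefficients unless stated otherwise.

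**Smoothing theory.** Put $\Xi_n=\mathrm{Top}(n)/O(n)$. The map $\Xi_n\to \mathrm{Top}/O$ is $(n+1)$-connected for $n\ge4$ ([KS, Essay V, §5], [FQ, Theorem 8.7A]). Hence $\Xi_4$ is 2-connected, with
$$\pi_3\Xi_4=\mathbb Z/2,\qquad \pi_4\Xi_4=0 .$$
A smooth structure on a topological $n$-manifold $X$ gives a section of the $\Xi_n$-bundle associated with its tangent bundle. For $n=4$, two sections are homotopic exactly when their primary difference in $H^3(X)$ vanishes. For two smooth structures this difference is $\mathrm{cs}$.

**Embedding calculus.** Let $\mathcal D$ be the simplicial category of manifolds $\sqcup_k\mathbb R$ and smooth embeddings. For a presheaf $\mathcal G$ on $\mathcal D$, let $T_k\mathcal G(L)$ be the space of maps $\mathrm{Emb}^s(-,L)\to\mathcal G$ on objects with at most $k$ components [BW]. For a smooth structure $M$ on $X$, put
$$\mathcal E_M=\mathrm{Emb}^s(-,M),\qquad \mathcal J_X=\mathrm{Emb}^t(-,X).$$
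The map $\mathrm{Emb}^s(L,M)\to T_k\mathcal E_M(L)$ is $k(n-3)$-connected, so it is an equivalence for $k=\infty$ and $n\geq 4$. The same holds for arcs rel boundary [GW, GK].

For $\mathcal G=\mathcal E_M$ or $\mathcal J_X$, we have [KnK, §3]
$$\mathcal G(\sqcup_k\mathbb R)\simeq \mathrm{Conf}_k(X)\times_{X^k}\mathcal G(\mathbb R)^k. \tag{1}$$
Since $T_1\mathcal G(\sqcup_k\mathbb R)\simeq\mathcal G(\mathbb R)^k$, it follows that
$$\mathcal E_M\simeq\mathcal J_X\times_{T_1\mathcal J_X}T_1\mathcal E_M,\qquad T_k\mathcal E_M\simeq T_k\mathcal J_X\times_{T_1\mathcal J_X}T_1\mathcal E_M. \tag{2}$$
Thus $\mathcal E_M$ is determined by $X$ and the map $\mathcal E_M(\mathbb R)\to\mathcal J_X(\mathbb R)$ of $\mathbb Z/2$-spaces, where $\mathbb Z/2$ reverses $\mathbb R$.

**Long knots.** The stage $T_2K$ is contractible, and $K$ is simply connected. The group $\pi_2K\cong\pi_2T_3K\cong\mathbb Z$ is identified with $\pi_5$ of the total fibre of the cube $S\mapsto\mathrm{Conf}_S(\mathbb R^4)$, $S\subset\{1,2,3\}$ [Bu, §3]. The space $\mathrm{Emb}^t_\partial(I,D^4)$ is contractible by the Alexander trick [ST, Lemma 3.1 and Proposition 3.4].

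## 3. Smooth and locally flat arcs

**Lemma 3.1.** *Let $Y$ be a topological space, and let $S\subset\mathrm{Sing}\,Y$ be a simplicial subset closed under precomposition with affine maps of simplices. For open $O\subset Y$ put $S(O)=S\cap\mathrm{Sing}\,O$. Let $U\mapsto O_U$ be an order-preserving map from a poset to the open subsets of $Y$. Suppose that $\{U: y\in O_U\}$ has contractible nerve for every $y\in Y$. Then $\operatorname{hocolim}_U S(O_U)\simeq S$.*

*Proof.* For $S=\mathrm{Sing}\,Y$ this is [Lu, Theorem A.3.1], and the same proof applies. By barycentric subdivision, the simplices subordinate to an open cover of $O$ form a subcomplex equivalent to $S(O)$. So $O\mapsto S(O)$ extends to a colimit-preserving functor from sheaves on $Y$ to spaces. Its right adjoint preserves limits and truncated objects, and therefore takes values in hypercomplete sheaves. Hence the functor inverts stalkwise equivalences. By hypothesis, $\operatorname{colim}O_U\to Y$ is one. ∎

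The next observation is in the spirit of [GRW].

**Lemma 3.2.** *An open inclusion $U\subset U'$ of contractible smooth 4-manifolds containing the ends of the arcs induces an equivalence on $\mathrm{Emb}^s_\partial(I,-)$.*

*Proof.* Remove the same finite set from both interiors. The inclusion remains a homology equivalence of simply connected spaces. By the Fadell–Neuwirth fibrations, it induces equivalences on all configuration spaces. Now apply (1) and convergence of the tower. ∎

*Proof of Theorem C.* A *tube* is the image of an open topological embedding $I\times\mathbb R^3\to W$ whose core has the prescribed end germs. (Tubes were used to study $\pi_1$ in [CK, Lemma 2.3].) Let $\mathcal U$ be the poset of tubes.

Locally flat arcs have normal bundles [FQ, §9.3], so the tubes containing a given arc form a cofiltered poset. Apply Lemma 3.1 to the set of arcs with the compact-open topology. This gives
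$$\mathrm{Emb}^c_\partial(I,W)\simeq\operatorname*{hocolim}_{U\in\mathcal U}\mathrm{Emb}^c_\partial(I,U),\qquad c=s,t .$$
For $c=t$ all terms are contractible, so $\mathrm{Emb}^t_\partial(I,W)\simeq|\mathcal U|$.

For $c=s$ all maps in the diagram are equivalences, by Lemma 3.2. So the homotopy fibre over $U\in|\mathcal U|$ is $\mathrm{Emb}^s_\partial(I,U)$. This is equivalent to $K$, because $U$ contains a smooth tubular neighbourhood of a smooth arc.

If $W$ is contractible, the fibre inclusion is an equivalence by Lemma 3.2. The base is then contractible. ∎

Let $V=\mathrm{Emb}^t(\mathbb R,\mathbb R^n)\simeq\mathrm{Top}(n)/\mathrm{Top}(n,1)$ be the topological Stiefel manifold. Define
$$\mathrm{ev}\colon V\to\mathrm{Conf}_2(\mathbb R^n),\qquad f\mapsto(f(-1),f(1)).$$
It restricts to an equivalence on the sphere $S^{n-1}\subset V$ of linear isometric embeddings. For $n=4$, let $F$ be the fibre of $\mathrm{ev}$.

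**Corollary 3.3.** *$F$ is 3-connected, and $\pi_4F\cong\pi_4(V,S^3)\cong\mathbb Z$.*

*Proof.* In either category, consider arcs in a half-space with a fixed initial germ at the boundary and a free interior end. They form a contractible space: push the initial segment forward by an ambient isotopy. Taking the germ at the free end is a fibration with base equivalent to $S^3$, respectively $V$. Its fibre is equivalent to the space of neat arcs in the half-space minus a ball.

So $\Omega S^3\to\Omega V$ is an instance of the map in Theorem C, and all its fibres are equivalent to $K$. Finally, $V$ is connected because $\Xi_4$ is. ∎

This corollary also follows from [ST, Theorem 2.3] and a theorem of Kurata; compare [CK, §3].

## 4. Sprays and the proof of Theorem B

A *spray* is a $\mathbb Z/2$-space $S$ with an equivariant map $S\to V$ whose composite with $\mathrm{ev}$ is an equivalence. Sprays and their equivalences over $V$ form a space $\Gamma_n$. Equivalently, $\Gamma_n$ is the space of equivariant sections of $\mathrm{ev}$.

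The group $\mathrm{Top}(n)$ acts on $\Gamma_n$. The linear spray $S^{n-1}\to V$ is $O(n)$-equivariant, so it defines a $\mathrm{Top}(n)$-map
$$\varphi\colon\Xi_n\to\Gamma_n .$$
A smooth structure $M$ on $X$ therefore gives a section $\sigma_M$ of the $\Gamma_n$-bundle over $X$.

**Lemma 4.1.** *A homotopy $\sigma_M\simeq\sigma_{M'}$ gives an equivalence $\mathcal E_M\simeq\mathcal E_{M'}$ over $\mathcal J_X$.*

*Proof.* The total space of the $V$-bundle over $X$ is equivalent to $\mathcal J_X(\mathbb R)$. The total space of the family of sprays $\sigma_M$, with its map to this space, is $S(TM)\simeq\mathcal E_M(\mathbb R)$. Apply (2). ∎

Since $T_\infty(-)(L)$ is functorial in $L$, Theorem B will follow once we show $\sigma_M\simeq\sigma_{M'}$.

### 4.1. Dimensions $n\ge5$

Include $H=\mathrm{Homeo}(S^{n-1})$ in $\mathrm{Top}(n)$ by coning. Send $(p,q)\in\mathrm{Conf}_2(S^{n-1})$ to the broken line formed by the rays through $p$ and $q$. This is an $H$-equivariant spray. It contains the linear spray $O(n)$-equivariantly, as the antipodal pairs. So $\varphi$ factors equivariantly through $\mathrm{Top}(n)/H$.

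Both $H$ and $O(n)$ act transitively on $S^{n-1}$, which gives $H/O(n)\simeq\Xi_{n-1}$. The cone on $f\in\mathrm{Top}(n-1)$ acts as $f\times\mathrm{id}$ on the open cone $\mathbb R^{n-1}\times(0,\infty)$. So the map $H/O(n)\to\Xi_n$ is stabilization, which is $n$-connected by §2.

Thus $\mathrm{Top}(n)/H$ is $n$-connected. Any two sections of a bundle with this fibre over an $n$-manifold are homotopic, so $\sigma_M\simeq\sigma_{M'}$.

### 4.2. Dimension four

From now on $n=4$ and $\Gamma=\Gamma_4$.

**Proposition 4.2.** *The map $\varphi\colon\Xi_4\to\Gamma$ is zero on $\pi_3$.*

*Proof.* Let $P$ be the Poincaré sphere, and let $\Delta$ be Freedman's compact contractible 4-manifold with boundary $P$ [FQ, §9.3]. Its double is homeomorphic to $S^4$. We may therefore take $\Delta\subset\mathbb R^4$, with a bicollar $P\times\mathbb R$ meeting $\Delta$ in $P\times(-\infty,0]$.

The product smooth structure on the bicollar, together with the trivialization of the tangent bundle of $\mathbb R^4$, gives a map $g\colon P\to\Xi_4$. It is essential, because the Kirby–Siebenmann invariant of $\Delta$ is the Rokhlin invariant of $P$, which is nonzero. So $g$ is the collapse $P\to S^3$ followed by the generator of $\pi_3\Xi_4$.

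The suspension of the punctured Poincaré sphere is contractible. By the Puppe sequence, it therefore suffices to show that $\varphi g$ is null-homotopic.

The map $\varphi g$ is the family of fibres of $\mathrm{Emb}^s(\mathbb R,P\times\mathbb R)\to P$, each regarded as a spray. It is enough to factor
$$\mathrm{Emb}^s(\mathbb R,P\times\mathbb R)\to V \tag{3}$$
equivariantly through a single spray. Indeed, every fibre then maps to that spray by an equivalence.

*Chords.* Let $\mathcal C$ be the space of locally flat $f\colon\mathbb R\to\mathbb R^4$ such that $f(-1,1)\subset\operatorname{int}\Delta$ and
$$f(t)=(p_\pm,|t|-1)\quad\text{on a neighbourhood of }\{\pm t\ge1\}.$$
The endpoint map $\mathcal C\to\mathrm{Conf}_2(P)$ is a fibration, since isotopies of $P$ extend over the collar. Its fibre is $\mathrm{Emb}^t_\partial(I,\Delta)$. Removing another boundary point from $\Delta$ does not change this fibre, and it makes $\Delta$ smoothable [FQ, §8.2]. By Theorem C the fibre is contractible. Hence $\mathcal C\simeq\mathrm{Conf}_2(P)$.

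*Sliding along chords.* For a $\mathbb Z/2$-space $Y\to\mathcal C$, let
$$\mathrm{Cyl}(Y)=P\cup (Y\times[-2,2])\cup P$$
be the double mapping cylinder of the two endpoint maps. Its involution also reverses $[-2,2]$. Define an equivariant map
$$j\colon \mathrm{Cyl}(\mathcal C)\to V,\qquad j(f,u)(t)=f(u+\tanh t).$$
At $u=\pm2$ this depends only on $p_\pm$, as required.

Both projections $\mathrm{Conf}_2(P)\to P$ have acyclic fibres, so $\mathrm{Cyl}(\mathcal C)$ has the homology of $S^3$. Also $\pi_1\mathrm{Conf}_2(P)=\pi_1P\times\pi_1P$, so $\mathrm{Cyl}(\mathcal C)$ is simply connected by van Kampen's theorem. Thus $\mathrm{Cyl}(\mathcal C)\simeq S^3$.

*Short chords.* Choose a smooth U-shaped plane curve $(\alpha(t),\beta(t))$, with $\alpha$ odd and $\beta$ even, equal to $(\pm1,|t|-1)$ for $\pm t\ge\frac12$. Its tangent direction turns monotonically from $(0,-1)$ through $(1,0)$ to $(0,1)$. For small $\epsilon>0$, the formula
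$$(p,v)\longmapsto\big(t\mapsto(\exp_p(\epsilon\alpha(t)v),\beta(t))\big)$$
defines an equivariant map $S(TP)\to\mathcal C$.

On $\mathrm{Cyl}(S(TP))$, the map $j$ takes values in $\mathrm{Emb}^s(\mathbb R,P\times\mathbb R)\simeq S(TP\oplus\mathbb R)$. Reparametrize level $u$ of the cylinder by the geodesic flow for time $\epsilon\alpha(u)$. This identifies $\mathrm{Cyl}(S(TP))$ with the fibrewise suspension of $S(TP)$, and $j$ with a fibrewise map of degree $\pm1$. So this restriction of $j$ is an equivalence.

We have factored (3) through $\mathrm{Cyl}(\mathcal C)$. Restricting to one fibre shows that
$$\mathrm{ev}\circ j\colon S^3\simeq\mathrm{Cyl}(\mathcal C)\to\mathrm{Conf}_2(\mathbb R^4)\simeq S^3$$
has a homotopy section. It is therefore an equivalence, and $\mathrm{Cyl}(\mathcal C)$ is a spray. ∎

*Proof of Theorem B for $n=4$.* Use the section defined by $M$ as the zero section of the $\Xi_4$-bundle.

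If $X$ is noncompact, it has the homotopy type of a 3-complex. The section defined by $M'$ can be made zero on the 2-skeleton. On each 3-cell it is then an element of $\pi_3\Xi_4$, and Proposition 4.2 applies.

If $X$ is closed, represent the Poincaré dual of $\mathrm{cs}$ by an embedded circle. As $w_1\smile\mathrm{cs}=0$, this circle has a neighbourhood $S^1\times D^3$ with trivial tangent bundle. The section defined by $M'$ is homotopic to the section supported there and given by
$$S^1\times D^3\to D^3/S^2\to\Xi_4,$$
where the last map is the generator. Proposition 4.2 applies again. ∎

## 5. A parity theorem

Let $\Phi$ be the fibre of $\varphi\colon\Xi_4\to\Gamma$. By Proposition 4.2 there is an exact sequence
$$0\to\pi_4\Gamma\to\pi_3\Phi\to\mathbb Z/2\to0 .$$

Evaluating a spray in the first coordinate direction gives a map $\Gamma\to F$. The fibre of $\Xi_4\to F$ is $\mathrm{Top}(4,1)/O(3)$. To see this, take fibres over $\mathrm{Conf}_2(\mathbb R^4)$ in the map $\mathrm{Top}(4)/O(3)\to V$. So the sequence above maps to
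$$0\to\pi_4F\to\pi_3(\mathrm{Top}(4,1)/O(3))\to\mathbb Z/2\to0 .$$
Fix an isomorphism $\pi_4F\cong\mathbb Z$. It extends uniquely to a homomorphism $\mu$ from the middle group to $\frac12\mathbb Z$. We also write $\mu$ for its composite with the map from $\pi_3\Phi$.

**Proposition 5.1.** *If $e\in\pi_3\Phi$ maps to the generator of $\mathbb Z/2$, then $\mu(e)\notin2\mathbb Z$.*

*Proof.* Let $G(3)$ be the monoid of self-equivalences of $S^2$, and let $G$ be the stable version. The action on $\mathbb R^4\smallsetminus\mathbb R$ gives a map $\mathrm{Top}(4,1)\to G(3)$, stably compatible with $\mathrm{Top}\to G$. It induces
$$\varepsilon\colon\pi_3(\mathrm{Top}(4,1)/O(3))\to\pi_3(G(3)/O(3)).$$

*Step 1: the target is $\mathbb Z/2$, and $\varepsilon$ vanishes on the image of $\pi_3\Phi$.*

Let $S^3$ act on $S^2$ by rotations. Send $f\colon S^2\to S^3$ to the map $z\mapsto f(z)z$. This is a fibration onto the identity component of $G(3)$, with fibre $\mathrm{Map}(S^2,S^1)\simeq S^1$. Hence
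$$\Omega^3(G(3)/O(3))\simeq\Omega^3(\mathrm{Map}(S^2,S^3)/S^3)\simeq\Omega^3\mathrm{Map}_*(D^3/S^2,BS^3).$$
Conjugation by $-1\in O(3)$ on the left corresponds to precomposition with $-1$ on the right. In particular,
$$\pi_3(G(3)/O(3))=\pi_5S^3=\mathbb Z/2\cdot\eta^2 .$$

The normal $S^2$-fibration of a locally flat line does not depend on its orientation, so it is defined over $V/\!/(\mathbb Z/2)$. A point of $\Phi$ is a linear structure on $\mathbb R^4$ together with an equivalence from its spray to the standard one. It therefore gives a linear structure on the spherical fibration $S(\lambda^\perp)$ over $\mathbb{RP}^3$, where $\lambda$ is the tautological line bundle. Quaternion multiplication gives $\lambda^\perp\cong3\lambda$.

Restrict to $\mathbb{RP}^2$. An element of $\pi_3\Phi$ then yields a map
$$\Sigma^3(\mathbb{RP}^2)^{3\lambda}=\Sigma^3(\mathbb{RP}^5/\mathbb{RP}^2)\to BS^3,$$
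whose restriction to the bottom cell $S^6$ is its value under $\varepsilon$. The source is $S^6\cup_2e^7\cup e^8$. Since $Sq^2$ is nonzero on $H^3(\mathbb{RP}^5)$, the top cell is attached by $\eta$ to the bottom cell. So the value of $\varepsilon$ is annihilated by composition with $\eta$. As $\eta^3\ne0$ in $\pi_6S^3$, this value is zero.

*Step 2.* Suppose that $\mu(e)$ is even. Subtract an even element of $\pi_4F$ from the image of $e$ to obtain $t\in\pi_3(\mathrm{Top}(4,1)/O(3))$ with $\mu(t)=0$. Then $t$ is torsion, $\varepsilon(t)=0$, and $t$ is nonzero in $\pi_3(\mathrm{Top}/O)$.

Since $\pi_2O(3)=0$ and $\varepsilon(t)=0$, we can lift $t$ to $\tilde t\in\pi_3\mathrm{Top}(4,1)$ with zero image in $\pi_3G(3)$. A multiple of $\tilde t$ comes from $\pi_3O(3)$, which injects into $\pi_3G(3)$. So $\tilde t$ is torsion.

The image of $\tilde t$ in $\pi_3\mathrm{Top}$ lies in
$$\ker(\pi_3\mathrm{Top}\to\pi_3G)\cong\pi_4(G/\mathrm{Top})\cong\mathbb Z.$$
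Being torsion, it is zero. This contradicts the nonvanishing of $t$ in $\pi_3(\mathrm{Top}/O)$. ∎

## 6. Proof of Theorem A

The case $\mathrm{cs}=0$ is covered by Theorem B. Let $X=\mathbb{RP}^4$, with standard smooth structure $M$, and let $Q$ be a smooth structure with $\mathrm{cs}\ne0$. For either structure, $\mathrm{Kn}$ has two components, $\mathrm{Kn}_0$ and $\mathrm{Kn}_1$, consisting of the null-homotopic and the essential knots.

### 6.1. Projective lines

Let $B=\mathrm{Gr}_2(\mathbb R^5)$ be the space of projective lines in $X$. Write $\gamma$ for its tautological bundle, and put
$$\lambda=\det\gamma,\qquad x=w_1(\gamma),\qquad w=w_2(\gamma).$$
In degrees at most 4, $H^*(B)$ is generated by $x$ and $w$ with the single relation
$$x^4+x^2w+w^2=0. \tag{4}$$
Also $Sq^1w=xw$ and $w_3(\gamma^\perp)=x^3$.

Let $\pi\colon E=\mathbb P(\gamma)\to B$ be the universal line. Write $\ell$ for its tautological line bundle and $y=w_1(\ell)$. The vertical tangent bundle of $E$ is $\lambda$, and $\gamma\cong\ell\oplus\ell\lambda$ on $E$.

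Let $\Pi$ be the space of paths in $S^4$ with antipodal endpoints. The energy is a Morse–Bott function on $\Pi$. Its critical manifolds consist of the geodesics of length $(2k+1)\pi$. Each is a copy of $V_2(\mathbb R^5)$, of index $6k$.

The space of essential loops in $X$ is $\Pi/\pm1$. It follows that $B\to(\Pi/\pm1)/\!/O(2)$ is 5-connected.

For an $O(2)$-space $Y$ over $\mathrm{Map}(S^1,X)$, let $Y_B$ be the pullback of $Y/\!/O(2)$ to $B$. Then $\mathrm{Emb}^s(S^1,Q)_B\to\mathrm{Kn}_1(Q)$ is 5-connected, and we identify their cohomology in degrees at most 4. Put
$$\mathcal P=T_2\mathcal E_Q(S^1)_B,\qquad\mathcal T=T_2\mathcal J_X(S^1)_B .$$
Fix a line $\kappa$. Let $\Psi_Q$ and $\Theta$ be the fibres of $\mathcal P$ and $\mathcal T$ over $\kappa$. Define $\Psi_M$ similarly.

### 6.2. Pairs of points

Let $\mathrm{Mb}$ be the Möbius band that compactifies the unordered pairs of distinct points on $\kappa$. Let $N$ be the fibre of $\mathrm{Conf}_2(X)\to X^2$.

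By [AS, Theorem B], a point of $\Psi=\Psi_M$ or $\Psi_Q$ consists of a section of the resulting $N$-fibration over $\mathrm{Mb}$, together with a lift over $\partial\mathrm{Mb}$ to the unit tangent spheres $S^3\to N$.

**Lemma 6.1.** *The space $\Psi$ is 3-connected, and $\pi_4\Psi$ is generated by the following class $\theta$. It is supported on a small interior disc of $\mathrm{Mb}$. There it is given by the image in $\pi_6N$ of the Hopf map in one summand of $\pi_7(X^2)$.*

*Proof.* The fibre of $\mathrm{Conf}_2(S^4)\to(S^4)^2$ is $\Omega S^4$. Each of the two arcs of $\kappa$ joining a pair determines a lift of that pair to $S^4$, up to sign. Together they give a map $N\to\Omega S^4\times\Omega S^4$.

Now
$$N\simeq\mathrm{fib}(S^4\smallsetminus\{\pm a\}\to S^4)\simeq S^3\times\Omega S^4.$$
Up to a shear, our map is the product of the suspension $S^3\to\Omega S^4$ and the identity. So it is an isomorphism on $\pi_i$ for $i\le5$, and on the torsion subgroup of $\pi_6$. The group $\pi_6N/\text{torsion}\cong\mathbb Z$ is generated by the Hopf class.

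Consequently the local systems $\pi_iN$ for $i\le 5$, and the torsion of $\pi_6N$, are direct images of systems $\pi_iS^3$ on the annulus of pairs with a chosen arc. The two boundary circles of this annulus correspond to arcs of length zero and of full length. The unit tangent sphere maps isomorphically to the first summand and trivially to the second.

For these coefficients, the obstruction cochains for $\Psi$ are thus the cochains of the annulus relative to one boundary circle. This complex is acyclic. As $\mathrm{Mb}$ is 2-dimensional, obstruction theory shows that $\Psi$ is 3-connected and that $\pi_4\Psi$ is a quotient of $H^2(\mathrm{Mb},\partial\mathrm{Mb};\pi_6N/\text{torsion})$. This group is cyclic, and its generator gives $\theta$. ∎

Since the map to $T_2$ is 2-connected, $\pi_1\mathrm{Kn}_1\cong\pi_1B=\mathbb Z/2$ for both smooth structures.

On the other hand, $H^1(\mathrm{Kn}_0)$ has dimension at least 2. Indeed, the double covers defined by orienting a knot and by lifting it to $S^4$ are independent, as one sees by moving a small circle. So any isomorphism between the cohomology rings of the two knot spaces must match their essential components.

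The projective lines give a map $B\to\mathrm{Kn}_1(M)$ that is nonzero on $H^1$. Theorem A therefore follows from the next statement.

**Proposition 6.2.** *No homomorphism $H^{\le4}(\mathrm{Kn}_1(Q))\to H^{\le4}(B)$ that preserves products and $Sq^1$ is nonzero in degree one.*

### 6.3. Triples of points

Let $h$ be the cohomology theory of the truncated sphere spectrum $\tau_{\le1}\mathbb S$. For a virtual bundle $\xi$ of rank $k$ on $Y$, write $h^\xi(Y)=h^0(Y^{-\xi})$. There is an exact sequence
$$H^{k-1}(Y;\mathbb Z^\xi)\xrightarrow{D}H^{k+1}(Y)\to h^\xi(Y)\to H^k(Y;\mathbb Z^\xi)\xrightarrow{D}H^{k+2}(Y), \tag{5}$$
where
$$D=Sq^2+w_1(-\xi)Sq^1+w_2(-\xi).$$
Call the image of a class in $H^k(Y;\mathbb Z^\xi)$ its *leading term*. The extension in (5) obeys a classical rule [LT], applied here to the Thom spectrum:

> (∗) If the leading term of $u$ is the twisted Bockstein of $z\in H^{k-1}(Y)$, then $2u$ is the image of $Dz$.

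Write
$$C(X)=\mathrm{Conf}_3(X),\qquad C'(X)=\operatorname*{holim}_{S\subsetneq\{a,b,c\}}\mathrm{Conf}_S(X).$$
We use the standard description of the third layer ([T], [KrK, Theorem A]), together with (1). A point of $T_2\mathcal J_X(S^1)$ gives an equivariant map to $C'(X)$ from the Fulton–MacPherson space of triples on $S^1$. It also gives a lift to $C(X)$ over the boundary. These data at a triple depend only on the data at its points and pairs. A lift to $T_3\mathcal J_X(S^1)$ is an extension of the boundary lift.

**A universal class.** Let $\Lambda=\Sigma_2\times\{\pm1\}$ act on $(C'(S^4),C(S^4))$ by exchanging $b,c$ and by the antipodal map. Denote its two sign representations by $\lambda$ and $\ell$, respectively.

Retract each $\mathrm{Conf}_2(S^4)$ onto the antipodal pairs. The fibre of $C'(S^4)$ over $(b,c)=(b,-b)$ is the homotopy pullback
$$(S^4\smallsetminus b)\times_{S^4}(S^4\smallsetminus -b),$$
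which is equivalent to the space of paths from $-b$ to $b$. The fibre of $C(S^4)$ maps to the meridians. Thus, $\Lambda$-equivariantly,
$$(C'(S^4),C(S^4))\simeq(\Pi,\text{minimal geodesics}),$$
with $\Sigma_2$ reversing paths.

The negative space at a geodesic of length $3\pi$ is spanned by the fields $\sin(\pi t)v$ and $\sin(2\pi t)v$, where $v$ is orthogonal to the plane of the geodesic. Reversal fixes the first field and negates the second.

As $\Lambda$-bundles, $\mathbb R^5$ is $5\ell$, the line through the midpoint of the geodesic is trivial, and the line through its endpoints is $\lambda$. So the negative bundle is
$$\omega=(5\ell-1-\lambda)\otimes(1+\lambda).$$
All further cells have dimension at least 12. The Thom class of the negative bundle therefore gives a class
$$u\in h^\omega\big(C'(S^4)/\!/\Lambda,\ C(S^4)/\!/\Lambda\big).$$
Its leading term evaluates to $\pm1$ on a generator of $\pi_6(C'(S^4),C(S^4))=\pi_6(\Omega S^4,S^3)\cong\mathbb Z$.

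**The obstruction.** Let $\mathcal X\to B$ be the bundle of compactified triples $(a,\{b,c\})$ on a line. Via $a$, it is the disc bundle of $1+\lambda$ over $E$.

Lift such a triple to $S^4$ along the arc from $b$ to $c$ through $a$. The ordered lift is well defined up to $\Lambda$. The associated line bundles are the bundles $\lambda$ and $\ell$ of §6.1. Distinct points of $X$ have distinct lifts, so we obtain a map
$$\mathcal T\times_B(\mathcal X,\partial\mathcal X)\to(C'(S^4),C(S^4))/\!/\Lambda .$$
Under this map $\omega$ pulls back to $5\gamma-2-2\lambda$. Pull back $u$ and apply the Thom isomorphism to obtain
$$o\in h^{5\gamma-3-3\lambda}(\mathcal T\times_BE).$$
Let $\bar o\in H^4$ be its leading term mod 2. Integrating along the circle gives
$$q=\pi_!(o)\in h^\xi(\mathcal T),\qquad s=\pi_!(y\,\bar o)\in H^4(\mathcal T),\qquad\text{where }\xi=5\gamma-3-4\lambda .$$

A lift to $T_3\mathcal J_X$ trivializes these classes. In particular, they vanish on families of embeddings. A lift over a subspace refines them to relative classes.

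The bundle $\xi$ has rank 3, and $w(-\xi)=(1+x)^4(1+x+w)^{-5}$. Hence
$$D=Sq^2+xSq^1+(x^2+w),\qquad D(w)=0,\qquad D(x^2)=x^2w. \tag{6}$$
A class in $H^2(-;\mathbb Z^\xi)$ reduces to a class $v$ with $Sq^1v=xv$. On $B$ the only such classes are $0$ and $w$, and $D$ kills both.

**Lemma 6.3.**

1. *The class $s$ is nonzero on $\theta$.*
2. *A reflection fixing the first axis acts trivially on $\pi_4F$. The leading term of $q$ gives an isomorphism $d\colon\pi_3\Theta\cong H^1(S^1;\pi_4F)\to\mathbb Z$.*

*Proof.* (1) Fix a point $a\in\kappa$ away from the pairs $\{b,c\}$ in the support of $\theta$. The disc of triples with distinguished point $a$ meets this support once, in its interior. So we must evaluate $u$ on the Hopf class in the $(b,c)$-factor of
$$\mathrm{fib}\big(C'(S^4)\to(S^4)^3\big)=(\Omega S^4)^3.$$
By symmetry we may use the $(a,b)$-factor instead. As $S^4\smallsetminus c$ is contractible, this factor maps by an equivalence to the fibre $\Omega S^4$ of $C'(S^4)$ over $(b,c)$. The Hopf class generates $\pi_6(\Omega S^4,S^3)$. So $\bar o$ is nonzero on $\theta\times\{a\}$. Since $y$ is nonzero on $\kappa$, the claim follows.

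(2) By Lemma 6.1, equation (2) and Corollary 3.3,
$$\pi_3\Theta\cong\pi_3(\Theta,\Psi_M)\cong H^1(S^1;\pi_4(V,S^3)).$$
The monodromy is a reflection, because $\kappa$ reverses orientation. This group is $\mathbb Z$ if the reflection acts trivially, and $\mathbb Z/2$ otherwise. It therefore suffices to show that $d$ is onto.

Tie a generator of $\pi_2K$ into $\kappa$ inside a small ball. By §2 and naturality of the layers, its image in $T_3$ comes from a class $\alpha$ in $\pi_2$ of the third layer. This class is supported near one triple in the ball. There it is a generator of $\pi_5$ of the total fibre for the ball.

The family of knots is topologically null-homotopic within the ball. Hence $\alpha$ is the boundary of a class $\tilde\alpha\in\pi_3\Theta$.

Three points of $\mathcal X$ lie over the chosen triple. When the distinguished point is the middle one, all three points lift to the same ball. By excision for the first nonzero triad homotopy group, this contributes $\pm1$ to $d(\tilde\alpha)$. In the other two cases, one point lifts to the antipodal ball. The contribution then factors through a product cube with contractible total fibre, so it is zero. Thus $d(\tilde\alpha)=\pm1$. ∎

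### 6.4. A reference section of $\mathcal P$

Choose $e\in\pi_3\Phi$ as in Proposition 5.1, and a point $p$ in the top cell of $X$.

Over $X\smallsetminus p\simeq\mathbb{RP}^3$, the section of the $\Xi_4$-bundle defined by $Q$ can be taken to be zero on $\mathbb{RP}^2$ and the generator on the 3-cell. Lift it to the $\Phi$-bundle using $e$. This is a homotopy $\sigma_Q\simeq\sigma_M$ over $X\smallsetminus p$. By Lemma 4.1 it gives an equivalence
$$\mathcal E_{Q\smallsetminus p}\simeq\mathcal E_{M\smallsetminus p}\quad\text{over }\mathcal J_{X\smallsetminus p}. \tag{7}$$

The twisted cellular coboundary of $\mathbb{RP}^4$ from degree 3 to degree 4 is $1+r$, where $r$ is a reflection. So the obstruction to extending the homotopy over $p$ is $e+re\in\pi_4\Gamma$.

Consider now the problem of compressing $\mathcal E_Q(\mathbb R)\to\mathcal J_X(\mathbb R)$ into $\mathcal E_M(\mathbb R)$, relative to (7). Its primary obstruction is $m$ times the Thom class of $p$, where
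$$m=\mu(e+re)=2\mu(e)\notin4\mathbb Z. \tag{8}$$
Here we used Lemma 6.3(2) and Proposition 5.1.

The lines through $p$ form a submanifold $\mathbb{RP}^3\subset B$, the transverse zero set of a section of $\gamma^\perp$. Let $B^\circ$ be the complement of an open tubular neighbourhood of it. Then $B$ is obtained from $B^\circ$ by attaching one cell in each of the dimensions $3,4,5,6$. Put
$$B'=B^\circ\cup e^3\cup e^4.$$
Restriction from $B$ to $B'$ is an isomorphism in degrees at most 3 and is injective in degree 4.

Let $U\in H^3(B',B^\circ;\mathbb Z^\xi)$ be the Thom class. Its image in $H^3(B';\mathbb Z^\xi)$ is the Euler class of $\gamma^\perp$. This class has order two and reduces to $x^3$. The group $H^4(B',B^\circ)$ is spanned by $xU$, whose image is $x^4$.

The lines parametrized by $B^\circ$ are smooth knots in $M\smallsetminus p$. Through (7) they give a section of $\mathcal P$ over $B^\circ$, whose image in $\mathcal T$ is the family of lines. By Lemma 6.1, it extends to a section
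$$\tau\colon B'\to\mathcal P .$$
The classes $\tau^*q$ and $\tau^*s$ come from relative classes on $(B',B^\circ)$. In particular,
$$\tau^*s\in\{0,x^4\}. \tag{9}$$

**Lemma 6.4.** *The relative class $\tau^*q$ has leading term $\pm mU$. If $m$ is even, then $\tau^*q\in h^\xi(B')$ is the image of $x^2w$ or of $x^2w+x^4$.*

*Proof.* The cell $e^3$ is a normal disc $D^3$. Over it, $\tau$ and the family of lines agree on the boundary, so they define an element of $\pi_3\Theta$. The coefficient of $U$ is the value of $d$ on this element.

In $H^1(S^1;\pi_4F)$, this element is the primary obstruction to compressing the map
$$(D^3,S^2)\times S^1\to(\mathcal E_Q(\mathbb R),\mathcal E_{Q\smallsetminus p}(\mathbb R))\to(\mathcal J_X(\mathbb R),\mathcal E_M(\mathbb R)).$$
The underlying map $D^3\times S^1\to X$ meets $p$ once, transversely. So the obstruction is $\pm m$, and Lemma 6.3(2) gives the first claim.

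The class $U$ lifts to some $\tilde U\in h^\xi(B',B^\circ)$, because the pair has no 5-cells. By (5), the class $\tau^*q$ equals $\pm m\tilde U$ plus a multiple of $xU$.

On $B'$, the Euler class of $\gamma^\perp$ is the twisted Bockstein of a class $z$ with $(Sq^1+x)z=x^3$. So $z$ is $x^2$ or $x^2+w$. By (∗) and (6), the absolute class $2\tilde U$ is the image of $x^2w$. If $m$ is even, then $m/2$ is odd by (8). The second claim follows. ∎

### 6.5. Proof of Proposition 6.2

Suppose that $f\colon H^{\le4}(\mathrm{Kn}_1(Q))\to H^{\le4}(B)$ preserves products and $Sq^1$ and is nonzero in degree one. Then $f(x)=x$. From $Sq^1w=xw$ we get $f(w)\in\{0,w\}$. Relation (4) excludes $0$, because $x^4\neq0$ on $B$. So $f$ is the identity on classes pulled back from $B$.

Since $\mathcal P\to B$ has 3-connected fibres, the leading term of $q$ on $\mathcal P$ is pulled back from $B$. By Lemma 6.4, it is $m$ times the Euler class of $\gamma^\perp$.

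*Suppose $m$ is odd.* Since $q$ vanishes on embeddings, $x^3=0$ on $\mathrm{Kn}_1(Q)$. This contradicts $f(x^3)=x^3\neq0$.

*Suppose $m$ is even.* Then $q|_{\mathcal P}$ is the image of a class in $H^4(\mathcal P)$. By Lemmas 6.1 and 6.3(1), this class has the form
$$R+\delta s,\qquad R\in H^4(B),\quad\delta\in\mathbb Z/2.$$
Pull it back along $\tau$. On $B'$, the first map in (5) is zero by (6). So (9) and Lemma 6.4 give
$$R\in\{x^2w,\ x^2w+x^4\}.$$
In particular, $R\neq0$.

Both $q$ and $s$ vanish on embeddings. By (5), there is therefore a class $v\in H^2(\mathrm{Kn}_1(Q))$ with
$$Sq^1v=xv,\qquad R=Dv=v^2+wv .$$
The first equation forces $f(v)\in\{0,w\}$. The second then gives
$$R=f(R)=f(v)^2+wf(v)=0,$$
a contradiction. This proves Proposition 6.2, and with it Theorem A. ∎

## References

[AS] G. Arone, M. Szymik, *Spaces of knotted circles and exotic smooth structures*, Canad. J. Math. 74 (2022); arXiv:1909.00978.

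[BW] P. Boavida de Brito, M. Weiss, *Manifold calculus and homotopy sheaves*, Homology Homotopy Appl. 15 (2013).

[Bu] R. Budney, *A family of embedding spaces*, Geom. Topol. Monogr. 13 (2008).

[C] J. C. Cha, *A homological approach to Dax invariants*, arXiv:2610.30837.

[CK] J. C. Cha, B. Kim, *Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual*, arXiv:2609.28598.

[CS] S. Cappell, J. Shaneson, *Some new four-manifolds*, Ann. of Math. 104 (1976).

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton Univ. Press, 1990.

[GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).

[GRW] S. Galatius, O. Randal-Williams, *The Alexander trick for homology spheres*, Int. Math. Res. Not. (2024).

[GW] T. Goodwillie, M. Weiss, *Embeddings from the point of view of immersion theory II*, Geom. Topol. 3 (1999).

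[HKT] I. Hambleton, M. Kreck, P. Teichner, *Nonorientable 4-manifolds with fundamental group of order 2*, Trans. Amer. Math. Soc. 344 (1994).

[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Studies 88, 1977.

[KnK] B. Knudsen, A. Kupers, *Embedding calculus and smooth structures*, Geom. Topol. 28 (2024), 353–392.

[KrK] M. Krannich, A. Kupers, *∞-operadic foundations for embedding calculus*, arXiv:2409.10991.

[LT] L. Larmore, E. Thomas, *Group extensions and principal fibrations*, Math. Scand. 30 (1972).

[Lu] J. Lurie, *Higher Algebra*, 2017.

[LXZ] J. Lin, Y. Xie, B. Zhang, preprint on the topological Dax isomorphism, 2026, as cited in [C].

[ST] P. Salvatore, V. Turchin, *On the smoothing theory delooping of disc diffeomorphism and embedding spaces*, arXiv:2407.14699.

[T] V. Turchin, *Context-free manifold calculus and the Fulton–MacPherson operad*, Algebr. Geom. Topol. 13 (2013).

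[V] O. Viro, *Space of smooth 1-knots in a 4-manifold: is its algebraic topology sensitive to smooth structures?*, Arnold Math. J. 1 (2015), 83–89.
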